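# Optimal-Size Additive Spanners under Vertex Faults

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every $n$-vertex graph has a $+2$ additive spanner with $O(n^{3/2})$ edges that tolerates the failure of any one vertex or edge. This improves the $\widetilde O(n^{5/3})$ bound of Parter and the $O(n^{5/3})$ bound of Bilò et al., and it is optimal even without faults. We also show that, for every fixed number of vertex faults, $\widetilde O(n^{4/3})$ edges suffice for constant additive error. For one fault the error is 12. The exponent $4/3$ is optimal as well.

## 1. Introduction

Graphs are simple, undirected and unweighted. A *fault* is a vertex or an edge. A spanning subgraph $H$ of $G=(V,E)$ is an *$f$-fault-tolerant ($f$-FT) $+\beta$ spanner* if
$$d_{H-F}(s,t)\le d_{G-F}(s,t)+\beta$$
for every $F\subseteq V\cup E$ with $|F|\le f$ and all $s,t\in V\setminus F$. This covers both the vertex-fault and the edge-fault model.

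### Previous results

**One vertex fault.** Parter [11] obtained error $+2$ with $\widetilde O(n^{5/3})$ edges and error $+6$ with $\widetilde O(n^{3/2})$ edges. Bilò, Grandoni, Gualà, Leucci and Proietti [5] improved these to $+2$ with $O(n^{5/3})$ edges and $+4$ with $O(n^{3/2}\sqrt{\log n})$ edges.

**Edge faults only.** For one fault, [5] gives errors $+2,+4,+10,+14$ with $O(n^{5/3})$, $O(n^{3/2})$, $\widetilde O(n^{7/5})$, $O(n^{4/3})$ edges, respectively. For $f$ faults, Braunschvig, Chechik, Peleg and Sealfon [9] obtain error $O(f)$ with $O(fn^{4/3})$ edges, and Bodwin and Parter [8] give subquadratic $+4$ spanners.

**Several vertex faults.** For constant error, the best bounds come from $+2$ spanners. Bodwin, Grandoni, Parter and Vassilevska Williams [7] obtain $\widetilde O(n^{2-1/(2^f+1)})$ edges for fixed $f$. For $f=2$, the preservers of Gupta and Khan [10] combined with the reduction in [5] give $O(n^{7/4})$ edges.

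To my knowledge these are the best previous bounds. The recent vertex-fault-tolerant $(\alpha,\beta)$-spanners of Parter, Popova and Tzalik [13] have multiplicative stretch $\alpha>1$.

### New results

**Theorem 1.** *Every $n$-vertex graph has a 1-FT $+2$ spanner with at most $9n^{3/2}+2n$ edges.*

**Theorem 2.** *Every $n$-vertex graph has a 1-FT $+12$ spanner with $O(n^{4/3}\log^{4/3}n)$ edges.*

**Theorem 3.** *For every $f\ge1$ there is $g(f)=2^{O(f^2)}$ such that every $n$-vertex graph has an $f$-FT $+g(f)$ spanner with $O_f(n^{4/3}\log^{1+f/3}n)$ edges.*

All constructions are deterministic and take polynomial time for fixed $f$.

| Vertex faults | Error | Previous size | New size | Lower bound |
|---|---|---|---|---|
| 1 | $+2$ | $O(n^{5/3})$ | $O(n^{3/2})$ | $\Omega(n^{3/2})$ |
| 1 | constant | $O(n^{3/2}\sqrt{\log n})$ | $\widetilde O(n^{4/3})$ | $n^{4/3-o(1)}$ |
| 2 | constant | $O(n^{7/4})$ | $\widetilde O(n^{4/3})$ | $n^{4/3-o(1)}$ |
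| fixed $f\ge 3$ | constant | $\widetilde O(n^{2-1/(2^f+1)})$ | $\widetilde O(n^{4/3})$ | $n^{4/3-o(1)}$ |

The lower bounds are known and hold without faults. Incidence graphs of projective planes have $\Omega(n^{3/2})$ edges and girth 6, so no proper subgraph is a $+3$ spanner. Abboud and Bodwin [1] proved that, for every $\varepsilon>0$, spanners with $O(n^{4/3-\varepsilon})$ edges need additive error $n^{\Omega_\varepsilon(1)}$ in the worst case.

Theorem 1 implies both all-pairs theorems of [11] and both vertex-fault bounds of [5]. It is also new for an edge fault. For an edge fault, Theorem 2 lowers the error 14 of [5] to 12, at a polylogarithmic cost in size. Theorem 3 is new only when vertices may fail.

### Ideas and credit

The earlier $+2$ constructions preserve exact post-fault distances from $\sigma$ cluster centers to all vertices. This can require $\Omega(\sqrt\sigma\,n^{3/2})$ edges [12], so that approach stops at $n^{5/3}$. We show that $O(n)$ edges per center suffice. The BFS tree of a center at one end of a replacement path forces the path to avoid certain bottleneck vertices of the center at the other end. Such paths are cheap to match.

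Section 2 uses the scheme of clustering plus BFS trees [2], in the fault-tolerant form of [5, 11]. It also uses the last-edge induction of [12].

Sections 3–5 use Woodruff's multiscale hitting sets [15] and Al-Dhalaan's small penalty on heavy edges [3]. They also use heavy-path decomposition [14], which was applied to vertex failures in [4, 6]. Grouping the vertices of a path by the fault that obstructs them is in the spirit of [9].

**Notation.** We write $d=d_G$. The number of edges of a walk $W$ is $|W|$. For a path $P$, the subpath between $x$ and $y$ is $P[x,y]$.

## 2. The optimal +2 spanner

### 2.1 A linear-size structure for one center

Fix a vertex $c$ and a BFS tree $T_c$ of its component. For $t\in V(T_c)$, let $\pi_t$ be the tree path from $c$ to $t$, and call $d(c,t)$ the *depth* of $t$. A $c$–$t$ walk is *short* if it has at most $d(c,t)+2$ edges. Define
$$D(t)=\{x\in V\setminus\{t\}:\ d(c,x)\ge2\text{ and }x\text{ lies on every short }c\text{–}t\text{ walk}\}.$$
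Since $\pi_t$ is short, $D(t)\subseteq V(\pi_t)$.

Let $\varphi\ne c$ be a vertex or edge of $T_c$. Put $q(\varphi)=\varphi$ if $\varphi$ is a vertex, and let $q(\varphi)$ be its deeper endpoint if it is an edge. Call $\varphi$ *shallow* if $q(\varphi)$ has depth at most 2. Each $\pi_t$ contains at most four shallow faults.

A *detour for $t$* is a $c$–$t$ path that follows $\pi_t$ up to a vertex $b\ne t$, and afterwards uses no edge of $\pi_t$ and no vertex of $\pi_t$ except $t$. We call $b$ its *branch vertex*.

The spanning subgraph $H_c$ contains, for each $t\in V(T_c)\setminus\{c\}$, the **last edge** of each of the following paths that exists:

- **(a)** the path $\pi_t$;
- **(b)** for each shallow $\varphi\neq t$ on $\pi_t$, one shortest $c$–$t$ path in $G-\varphi$;
- **(c)** for each $j\in\{0,1,2\}$, one detour for $t$ of length at most $d(c,t)+j$, chosen with branch vertex as close to $c$ as possible;
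- **(d)** one shortest $c$–$t$ path in $G-D(t)$.

Thus $T_c\subseteq H_c$, and $H_c$ has at most $(1+4+3+1)n=9n$ edges.

**Lemma 4.** *Let $\varphi\ne c$ be a fault in $T_c$, and let $t\ne\varphi$ be a vertex of $T_c$. If $\varphi$ is shallow or $d_{G-\varphi}(c,t)\le d(c,t)+2$, then $d_{H_c-\varphi}(c,t)=d_{G-\varphi}(c,t)$.*

*Proof.* We use induction on $\ell=d_{G-\varphi}(c,t)$, and may assume $0<\ell<\infty$. It suffices to find a shortest $c$–$t$ path in $G-\varphi$ whose last edge $t't$ is in $H_c$. Indeed, then $d_{G-\varphi}(c,t')=\ell-1$. The hypothesis holds for $t'$, because $\ell\le d(c,t)+2$ implies $\ell-1\le d(c,t')+2$.

If $\pi_t$ avoids $\varphi$, use (a). If $\varphi$ is shallow and lies on $\pi_t$, use (b). Otherwise $\ell=d(c,t)+j$ for some $j\in\{0,1,2\}$. Let $W$ be a shortest $c$–$t$ path in $G-\varphi$, and let $b$ be its last vertex in $V(\pi_t)\setminus\{t\}$.

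If $\pi_t[b,t]$ avoids $\varphi$, then $W[c,b]$ followed by $\pi_t[b,t]$ is a shortest path in $G-\varphi$ that ends with a tree edge.

Otherwise $\varphi$ lies on $\pi_t$ strictly between $b$ and $t$. The path $W[b,t]$ has no interior vertex on $\pi_t$ and differs from $\pi_t[b,t]$, so it uses no edge of $\pi_t$. Hence $\pi_t[c,b]$ followed by $W[b,t]$ is a detour of length at most $\ell$. The detour chosen in (c) for this $j$ therefore branches at or before $b$. It avoids $\varphi$ and has length at most $\ell$, as required. ∎

**Lemma 5.** *Let $\varphi\ne c$ be a fault in $T_c$. Put $q=q(\varphi)$ and $G'=G-\varphi-D(q)$. Then every vertex $t$ of $G'$ satisfies*
$$d_{H_c-\varphi}(c,t)\le d_{G'}(c,t).$$

*Proof.* We use induction on $d_{G'}(c,t)$, which we may assume finite. Since $G'\subseteq G-\varphi$, we are done if Lemma 4 applies, in particular if $t=c$. So assume that $\varphi$ is not shallow and that every short $c$–$t$ walk contains $\varphi$. Every such walk, including $\pi_t$, then contains $q$. We need three facts.

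1. *$D(q)\subseteq D(t)$.* The prefix of a short $c$–$t$ walk up to $q$ has length at most $d(c,t)+2-d(q,t)=d(c,q)+2$. It therefore contains $D(q)$. Also $t\notin D(q)$, since $t$ is in $G'$.

2. *If $x\in D(t)$ precedes $q$ on $\pi_t$, then $x\in D(q)$.* Otherwise some short $c$–$q$ walk avoids $x$. Appending $\pi_t[q,t]$ gives a short $c$–$t$ walk that avoids $x$, a contradiction.

3. *Deleting $D(t)$ deletes $\varphi$.* If $\varphi$ is a vertex, it has depth at least 3 and differs from $t$, so $\varphi\in D(t)$. If $\varphi$ is an edge $pq$, then $p$ has depth at least 2 and differs from $t$, so $p\in D(t)$.

Facts 1 and 3 give $G-D(t)\subseteq G'$. Let $W$ be a shortest $c$–$t$ path in $G'$.

Suppose $W$ contains a vertex $b\ne t$ of $\pi_t[q,t]$. Since $b\neq\varphi$, the path $\pi_t[b,t]$ lies in $H_c-\varphi$. Induction applied to $b$ gives
$$d_{H_c-\varphi}(c,t)\le |W[c,b]|+d(b,t)\le|W|.$$

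Otherwise, by Fact 2, $W$ avoids all of $D(t)$. Then the path chosen in (d) exists, has length at most $|W|$, and lies in $G'$. Its last edge $t't$ belongs to $H_c-\varphi$, and $d_{G'}(c,t')\le|W|-1$. Induction applied to $t'$ finishes the proof. ∎

### 2.2 Proof of Theorem 1

**Construction.** Start with $C=\emptyset$. Call a vertex *needy* if it has fewer than two neighbors in $C$. While some $u\notin C$ has at least $4\sqrt n$ needy neighbors, add $u$ to $C$. The sum $\sum_x\min\{2,|N(x)\cap C|\}$ is at most $2n$ and grows by at least $4\sqrt n$ in each step. Hence $|C|\le\sqrt n/2$ at the end.

Let $H$ consist of:

- the edges from each vertex to two of its neighbors in $C$, or to all of them if it has fewer;
- all other edges incident to needy vertices;
- the graphs $H_c$ for $c\in C$.

The first group has at most $2n$ edges. Each edge in the second group joins a needy vertex to a vertex outside $C$, so there are at most $4n^{3/2}$ of them. The third group has at most $4.5\,n^{3/2}$ edges.

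**Stretch.** Fix $F$ with $|F|\le1$. Suppose some pair satisfies $d_{H-F}(s,t)>d_{G-F}(s,t)+2$. Choose such a pair with $d_{G-F}(s,t)$ minimum, and let $P$ be a shortest $s$–$t$ path in $G-F$. Then
$$d_{H-F}(s,x)>|P[s,x]|\qquad\text{for every }x\in V(P)\setminus\{s\}.\tag{1}$$
Otherwise, minimality applied to $(x,t)$ would give $d_{H-F}(s,t)\le|P[s,x]|+|P[x,t]|+2$.

By (1), the first edge of $P$ is not in $H$. By symmetry, neither is the last. So $s$ and $t$ are not needy. The fault destroys at most one of the two selected edges at each of them, so there are $c,c'\in C$ with $sc,\,tc'\in E(H-F)$.

If the path from $c$ to $t$ in $T_c$ avoided $F$, we would have
$$d_{H-F}(s,t)\le1+d(c,t)\le d(s,t)+2.$$
Hence $F=\{\varphi\}$, where $\varphi\ne c$ lies in $T_c$. Symmetrically, $\varphi$ lies on the path $R$ from $s$ to $c'$ in $T_{c'}$. Define $q=q(\varphi)$ and $D(q)$ with respect to the center $c$. Since $R$ contains $\varphi$, it contains $q$.

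We claim that **$P$ avoids $D(q)$**. Let $x\in D(q)$. The edge $cs$ followed by $R[s,q]$ is a walk of length $1+d(s,q)\le d(c,q)+2$, so it contains $x$. By the definition of $D(q)$, we have $x\notin\{c,s,q\}$. Thus $x$ is an interior vertex of $R[s,q]$.

The path $R[s,x]$ lies in $H$, is a shortest path of $G$, and avoids $q$ and hence $\varphi$. So $d_{H-F}(s,x)=d(s,x)$. By (1), $x\notin V(P)$, which proves the claim.

The edge $cs$ followed by $P$ is therefore a walk in $G-\varphi-D(q)$. Lemma 5 gives $d_{H-F}(c,t)\le|P|+1$. Hence $d_{H-F}(s,t)\le|P|+2$, a contradiction. ∎

## 3. A construction with $\widetilde O(n^{4/3})$ edges

One construction proves both Theorem 2 and Theorem 3. Each pair of centers prepares for only polylogarithmically many fault sets. If two targets are obstructed by a fault in the same way, their tree paths leave that fault through the same vertex. This provides a route between the two targets that bypasses the fault.

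Fix $f\ge1$. Constants in the size bounds may depend on $f$. Put
$$L=1+\log_2n,\qquad \Delta=n^{1/3}L^{1+f/3}.$$
We may assume that $n$ is large enough for $\Delta\ge2f$, since otherwise we can take $H=G$.

A vertex is *heavy* if its degree in $G$ is at least $\Delta$. An edge is *heavy* if both its endpoints are heavy. A *scale* is a power of two $h$ with $1\le h<2n$. A path with $k\ge1$ heavy vertices *has scale $h$* if $h/2<k\le h$.

### 3.1 The construction

**Centers.** For every $F$ with $|F|\le f$ and every pair $s,t$ connected in $G-F$, including $s=t$, fix one shortest $s$–$t$ path in $G-F$. Call these paths and their subpaths *$F$-canonical*.

Let $P$ be $F$-canonical of scale $h$. In $G-F$, each heavy vertex has at least $\Delta-f\ge\Delta/2$ neighbors, and each vertex has at most three neighbors on $P$. So at least $h\Delta/12$ vertices are adjacent in $G-F$ to a heavy vertex of $P$.

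There are $n^{O(f)}$ pairs $(F,P)$. The greedy hitting-set algorithm therefore gives a set $S_h$ of size $O(nL/(h\Delta))$ that meets all these neighborhoods. If there is no such path, take $S_h=\emptyset$. Let $S=\bigcup_hS_h$, so that $|S|=O(nL/\Delta)$.

**Weights.** Let $w_h$ assign weight $1+1/(8h)$ to heavy edges and weight 1 to all other edges. Every weight is at most $9/8$, and $w_h\le w_{h'}$ whenever $h'\le h$. A walk $W$ traverses heavy edges exactly
$$8h\,\bigl(w_h(W)-|W|\bigr)\tag{2}$$
times. We write $d^h$ for distance under $w_h$.

**Trees and turns.** For $r\in S_h$ and $B\subseteq V\setminus\{r\}$ with $|B|\le f$, fix a $w_h$-shortest-path tree rooted at $r$ that spans the component of $r$ in $G-B$. Let $Q(h,r,B,y)$ be its path from $r$ to $y$, when there is one.

Each non-leaf vertex *prefers* one child whose subtree is largest. An interior vertex of $Q(h,r,B,y)$ is a *turn* if the path continues from it to a non-preferred child. The subtree size at least halves at each turn, so a path has at most $\log_2n$ turns.

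**Lists.** Let $\mathcal L(h,r,y)$ be the smallest family of vertex sets that contains $\emptyset$ and obeys the following rule. If $B$ is in the family, $|B|<f$, and $u$ is a turn of $Q(h,r,B,y)$, then $B\cup\{u\}$ is in the family. Thus
$$|\mathcal L(h,r,y)|\le\sum_{i=0}^f(\log_2n)^i\le L^f.$$

**The spanner.** The graph $H$ contains the following edges.

- **(H1)** All non-heavy edges.
- **(H2)** For each heavy vertex and each scale $h$, the edges to $f+1$ of its neighbors in $S_h$, or to all of them if it has fewer.
- **(H3)** For each pair $c,c'\in S$, the paths found by the following recursion, started at $F'=\emptyset$. Choose a $c$–$c'$ path of length at most 3 in $G-F'$, if one exists. If $|F'|<f$, recurse on $F'\cup\{\varphi\}$ for each of its at most five edges and interior vertices $\varphi$.
- **(H4)** For each scale $h$, each $r\in S_h$, each $y\in S$ and each $B\in\mathcal L(h,r,y)$, the $52h$ heavy edges of $Q(h,r,B,y)$ nearest to $y$, or all its heavy edges if it has fewer.

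These groups have $O(n\Delta)$, $O(nL)$, $O(|S|^2)$ and
$$O\Big(\sum_h|S_h|\,|S|\,L^fh\Big)=O(n^2L^{f+3}/\Delta^2)$$
edges, respectively. Hence $|E(H)|=O(n^{4/3}L^{1+f/3})$, as both theorems require.

### 3.2 Basic properties

For the rest of the paper, fix $F$ with $|F|\le f$ and an $F$-canonical path $P=p_0p_1\cdots p_\ell$. We must bound $d_{H-F}(p_0,p_\ell)-\ell$.

We identify intervals of indices with subpaths of $P$, and call an index $a$ heavy if $p_a$ is heavy. By (H1), an interval lies in $H-F$ up to its first heavy index and from its last heavy index onward. If it has no heavy index, it lies entirely in $H-F$.

By (H2), a heavy vertex with a neighbor in $S_h$ in $G-F$ also has one in $H-F$. A single heavy vertex $p_a$ is an $F$-canonical path of scale 1, so it has a neighbor in $S$ in $H-F$.

**Lemma 6.** *Let $a<b$ be consecutive heavy indices. Let $c,c'\in S$ be adjacent in $H-F$ to $p_a,p_b$, respectively. Then $d_{H-F}(c,c')\le b-a+2$, and so $d_{H-F}(p_a,p_b)\le b-a+4$. In particular, the endpoints of every edge of $P$ are at distance at most 5 in $H-F$.*

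*Proof.* If $b>a+1$, no edge of $P$ between $p_a$ and $p_b$ is heavy, and (H1) applies.

If $b=a+1$, then $c,p_a,p_b,c'$ is a walk in $G-F$, so the recursion in (H3) finds a path whenever $F'\subseteq F$. Follow the recursion, each time adding to $F'$ an element of $F$ on the chosen path. After at most $f$ steps the chosen path avoids $F$. ∎

**Lemma 7.** *Let $I$ be an interval of scale $h$, and let $m,a\in I$. Let $r\in S_h$ and $c\in S$ be adjacent in $G-F$ to $p_m$ and $p_a$, respectively. Let $B\in\mathcal L(h,r,c)$ with $B\subseteq F$. Then $Q=Q(h,r,B,c)$ exists and*
$$w_h(Q)\le|a-m|+9/4.$$
*If $Q$ avoids $F$, then $Q\subseteq H-F$ and $|Q|\le|a-m|+2$.*

*Proof.* The walk $r,p_m,\dots,p_a,c$ lies in $G-F\subseteq G-B$. It has $|a-m|+2$ edges, of which at most $(h-1)+2\le2h$ are heavy. This proves existence and the weight bound. The bound on $|Q|$ follows by integrality.

If $Q$ avoids $F$, then $|Q|\ge|a-m|-2$, because $P$ is shortest in $G-F$. By (2), $Q$ has at most $8h\cdot\frac{17}4=34h$ heavy edges. So (H1) and (H4) contain all of $Q$. ∎

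### 3.3 Good indices and types

Let $I$ be an interval of scale $h$, and let $A\subseteq F$. We *classify $I$ with respect to $A$* as follows.

By the choice of $S_h$ and (H2), there are a heavy index $m\in I$ and a vertex $r\in S_h$ with $p_mr\in E(H-F)$. For every heavy $a\in I$, choose $c_a\in S$ with $p_ac_a\in E(H-F)$, taking $c_m=r$.

For each heavy $a\in I$, start with $B=\emptyset$. While $Q(h,r,B,c_a)$ has a turn that belongs to $A$, add one such turn to $B$. Throughout, $B\subseteq A$ and $B\in\mathcal L(h,r,c_a)$, and the path exists by Lemma 7. Let $B_a$ and $Q_a$ be the final set and path.

Call $a$ *good* if $Q_a$ avoids $A$. Otherwise $a$ is *bad*, and its *type* is $(B_a,\varphi_a)$, where $\varphi_a$ is the last element of $A$ met when traversing $Q_a$ from $r$. The index $m$ is good. There are at most $|A|\,2^{|A|-1}$ types, since $B_a\subseteq A\setminus\{\varphi_a\}$.

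**Lemma 8.** *Suppose $a$ and $b$ have the same type $(B,\varphi)$. Let $z=\varphi$ if $\varphi$ is a vertex, and let $z$ be its endpoint farther from $r$ on $Q_a$ if it is an edge. There is a $c_a$–$c_b$ walk $U$, consisting of a reversed suffix of $Q_a$ and a suffix of $Q_b$, that avoids $A$ and satisfies*
$$w_h(U)\le d^h_{G-B}(c_a,z)+d^h_{G-B}(z,c_b).$$

*Proof.* The paths $Q_a$ and $Q_b$ lie in the same rooted tree, and both contain $\varphi$. If $\varphi$ is an edge, put $u=z$. If $\varphi$ is a vertex, it is interior to both paths, because $r,c_a,c_b\notin F$. By the stopping rule it is a turn of neither path. So both continue to its preferred child, which we call $u$.

Let $U$ be the reverse of $Q_a[u,c_a]$ followed by $Q_b[u,c_b]$. It avoids $A$, because $\varphi$ is the last element of $A$ on each path. The weight bound holds because $Q_a[z,c_a]$ and $Q_b[z,c_b]$ are $w_h$-shortest paths in $G-B$. ∎

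## 4. One fault: proof of Theorem 2

Let $f=1$. We may assume that $P$ has a heavy index. Let $i$ and $j$ be its first and last heavy indices. It suffices to show that $d_{H-F}(p_i,p_j)\le j-i+12$.

Let $h$ be the scale of $I=[i,j]$, and classify $I$ with respect to $A=F$. Lemma 7 gives
$$d_{H-F}(r,c_a)\le|a-m|+2\qquad\text{for every good }a.\tag{3}$$
We claim that also
$$d_{H-F}(c_a,c_b)\le b-a+4\qquad\text{for all bad }a\le b.\tag{4}$$

If there are bad indices, then $F=\{\varphi\}$ and they all have type $(\emptyset,\varphi)$. Let $h'\le h$ be the scale of $[a,b]$. Choose $m'\in[a,b]$ and $r'\in S_{h'}$ adjacent to $p_{m'}$ in $G-F$. By Lemma 7, the paths $Q(h',r',\emptyset,c_a)$ and $Q(h',r',\emptyset,c_b)$ together form a $c_a$–$c_b$ walk $W$ with
$$w_h(W)\le w_{h'}(W)\le b-a+9/2.$$
If $W$ avoids $\varphi$, then it lies in $H-F$ by Lemma 7, and (4) follows.

Otherwise $W$ visits the vertex $z$ of Lemma 8. The walk $U$ of that lemma then satisfies $w_h(U)\le w_h(W)\le b-a+9/2$, so $|U|\le b-a+4$. Since $U$ avoids $F$, we also have $|U|\ge b-a-2$. By (2), $U$ traverses heavy edges at most $8h\cdot\frac{13}2=52h$ times. Both suffixes forming $U$ therefore lie in $H$, by (H1) and (H4). This proves (4).

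If $i$ and $j$ are both good, or both bad, then (3) or (4) gives $d_{H-F}(c_i,c_j)\le j-i+4$.

Otherwise assume by symmetry that $i$ is bad and $j$ is good. Let $b$ be the largest bad index below $m$, and let $b'$ be the next heavy index. Then $b'\le m$ and $b'$ is good. Route through $c_i,c_b,c_{b'},r,c_j$, using (4), Lemma 6, and (3) twice:
$$d_{H-F}(c_i,c_j)\le(b-i+4)+(b'-b+2)+(m-b'+2)+(j-m+2)=j-i+10.$$
In all cases, adding the edges $p_ic_i$ and $c_jp_j$ gives error at most 12. ∎

## 5. Many faults: proof of Theorem 3

We use induction on the number of faults that can still interfere with nearly shortest paths.

Let $I$ be an interval of scale $h$, and let $A\subseteq F$. Call $(I,A)$ *safe* if, for all $a,b\in I$, every $p_a$–$p_b$ walk in $G-A$ that contains an element of $F$ has $w_h$-weight at least $|a-b|+5$. If $I$ has no heavy index, we regard $(I,A)$ as safe for every $A$.

Define
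$$g(0)=6,\qquad g(k)=6+k2^k\bigl(2g(k-1)+72\bigr).$$
Then $g(k)\le15k2^k\,g(k-1)$, so $g(k)=2^{O(k^2)}$.

The pair $([0,\ell],F)$ is vacuously safe, and $g$ is increasing. Theorem 3 therefore follows from the next lemma.

**Lemma 9.** *If $I=[i,j]$, the pair $(I,A)$ is safe, and $|A|=k$, then $d_{H-F}(p_i,p_j)\le j-i+g(k)$.*

*Proof.* We use induction on $k$. If $I$ has no heavy index, it lies in $H-F$. Otherwise let $h$ be its scale, and classify $I$ with respect to $A$.

**Step 1: good indices reach $r$.** Let $a$ be good. Extend $Q_a$ by the edges $p_mr$ and $c_ap_a$. The resulting walk avoids $A$. By Lemma 7, its weight is at most
$$|a-m|+\tfrac94+2\cdot\tfrac98<|a-m|+5.$$
By safety, it avoids $F$. Lemma 7 now gives
$$d_{H-F}(p_a,r)\le|a-m|+3.\tag{5}$$
If $k=0$, all heavy indices are good. Applying (5) to the first and last of them proves the base case. Assume from now on that $k\ge1$.

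**Step 2: indices of the same type reach each other.** Let $a<b$ have the same type $(B,\varphi)$. We show that
$$d_{H-F}(p_a,p_b)\le b-a+2g(k-1)+68.\tag{6}$$

Take $z$ and $U$ from Lemma 8. Put $A'=A\setminus\{\varphi\}$ and $\rho(v)=d^h_{G-A'}(z,v)$. The path $Q_a[z,c_a]$ avoids $A'$, so $\rho(p_a)$ is finite. Since $B\subseteq A'$, Lemma 8 gives
$$w_h(U)\le\rho(c_a)+\rho(c_b)\le\rho(p_a)+\rho(p_b)+\tfrac94.$$

Every $p_a$–$p_b$ walk in $G-A$ has weight at least $b-a$. If the walk avoids $F$, this holds because $P$ is shortest in $G-F$. Otherwise it holds by safety. Applying this to $U$ extended by $p_ac_a$ and $c_bp_b$ yields
$$\rho(p_a)+\rho(p_b)\ge b-a-\tfrac92.$$

Set $\mu=a+\rho(p_a)$. The weight of any subpath of $I$ exceeds its length by at most $1/8$. For each index $x\in[a,b]$, the triangle inequality therefore gives
$$\rho(p_x)\ge\rho(p_a)-(x-a)-\tfrac18=\mu-x-\tfrac18,$$
$$\rho(p_x)\ge\rho(p_b)-(b-x)-\tfrac18\ge x-\mu-\tfrac{37}8.$$
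Thus $\rho(p_x)\ge|x-\mu|-5$. Consider the possibly empty intervals
$$I_1=\{x\in[a,b]:x\le\mu-8\},\qquad I_2=\{x\in[a,b]:x\ge\mu+8\}.$$

We check that $(I_1,A')$ and $(I_2,A')$ are safe. Let $x,y$ lie in the same one of these intervals, and let $W$ be a $p_x$–$p_y$ walk in $G-A'$ that contains an element of $F$.

- If $W$ avoids $\varphi$, it lies in $G-A$. Then $w_h(W)\ge|x-y|+5$ by the safety of $(I,A)$.
- If $W$ contains $\varphi$, it visits $z$. Then
$$w_h(W)\ge\rho(p_x)+\rho(p_y)\ge|x-\mu|+|y-\mu|-10\ge|x-y|+6.$$

A subinterval of $I$ with a heavy index has scale $h'\le h$, and $w_{h'}\ge w_h$. So both pairs are safe.

By induction, each of $I_1,I_2$ can be crossed in $H-F$ with additive error at most $g(k-1)$. Every edge $p_xp_{x+1}$ of $[a,b]$ that lies in neither interval has $\mu-9<x<\mu+8$. There are at most 17 such edges, and by Lemma 6 each contributes error at most 4. This proves (6).

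**Step 3: routing from $p_i$ to $r$.** Follow $P$ from $p_i$ to the first heavy index, which is at most $m$. While the current heavy index $a$ is bad, do the following.

1. Move to the largest index $b<m$ of the same type as $a$. If $b\ne a$, use (6).
2. Move from $b$ to the next heavy index, using Lemma 6. This index is at most $m$.

Each round moves forward along $P$ and adds error at most $2g(k-1)+72$. No type occurs in two rounds, so there are at most $k2^{k-1}$ rounds. The process ends at a good index, from which (5) takes us to $r$. Hence
$$d_{H-F}(p_i,r)\le m-i+3+k2^{k-1}\bigl(2g(k-1)+72\bigr).$$
The symmetric argument gives the same bound for $d_{H-F}(p_j,r)$, with $j-m$ in place of $m-i$. The two bounds sum to $j-i+g(k)$. ∎

## 6. Open questions

Theorem 1 determines the worst-case size of 1-FT $+2$ and $+3$ spanners up to a constant factor. Theorem 3 determines the best exponent attainable with constant error for every fixed $f$.

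The errors in Theorems 2 and 3 are not claimed to be optimal. Without faults, error 6 is attainable with $\widetilde O(n^{4/3})$ edges (see [15]), and I do not know whether this holds under one fault. I also do not know whether $g(f)$ can be made linear in $f$, as it can for edge faults.
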